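\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\la}{\label}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\title{Anomalous dissipation for stationary Navier-Stokes equations in $\T^3$ with generic smooth forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We study the Navier-Stokes equations on the three dimensional torus, driven by a smooth force that depends neither on time nor on viscosity. For a residual set of such forces and for every $\varepsilon>0$ we find viscosities $\nu_n\to0$ and smooth stationary solutions of zero mean whose rate of dissipation of energy converges to $\varepsilon$. Their velocities are bounded by a fixed power of $\log(1/\nu_n)$. Thus, for a generic smooth force, the Doering-Foias bound is attained up to a logarithmic factor, and the energy flux is constant over an inertial range.

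\medskip
\noindent{\bf key words} Inviscid limit, anomalous dissipation, stationary solutions, generic forces.

\section{Introduction}

A steadily stirred three dimensional fluid is expected to dissipate energy at a rate that does not go to zero with the viscosity. In the formulation of Constantin and Ramos (\cite{cr}) the force is held fixed, the dissipation is averaged over an infinite time,
$$
\varepsilon^{\nu}=\limsup_{t\to\infty}\frac{\nu}{t}\int_0^t\|\nabla u(s)\|_{L^2}^2ds,
$$
and only afterwards is $\nu$ sent to zero. They showed that the analogous anomaly for enstrophy does not occur in damped two dimensional flow. A similar negative answer was obtained for the surface quasi-geostrophic equation in (\cite{ctv}). The question behind both papers is whether $\varepsilon^\nu$ can have a positive finite limit in three dimensions. We show that it can, and that a generic smooth force admits such solutions.

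The size of the velocity is an essential part of the question. Without damping there are laminar solutions for which both $\varepsilon^\nu$ and the root mean square velocity $U^\nu$ are of order $1/\nu$. The existence of periodic solutions with bounded average dissipation is listed among the open problems in (\cite{ctv}). For a smooth force one has the upper bound (\cite{df})
\be
\varepsilon^\nu\le C\left((U^\nu)^3+\nu (U^\nu)^2\right),
\la{dfb}
\ee
and turbulence theory predicts that $U^\nu$ and $\varepsilon^\nu$ are both of order one. The weaker requirement $\nu(U^\nu)^2\to0$ was identified in (\cite{bcpw}) as the hypothesis under which flux laws hold.

The examples known to us use forces that vary with the viscosity or have limited regularity. On finite time intervals, anomalous dissipation was obtained in (\cite{bdl}) with forces bounded in $C^\alpha$, $\alpha<1$. This was followed by examples near the Onsager regularity (\cite{bccds}, \cite{cp}), with time independent H\"older forces (\cite{js}), and in other geometries (\cite{li}). The closest result on long time averages is due to Cheskidov (\cite{ch}), who attains (\ref{dfb}) with time periodic forces $f^\nu$ that converge in $C({\mathbb R};L^2)$. In all these works the force is manufactured from the solution.

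Our main result, Theorem \ref{main}, concerns a dense $G_\delta$ set of smooth, divergence-free, time independent forces of zero mean on $\T^3$. For each force in this set and each $\varepsilon>0$ there are $\nu_n\to0$ and smooth stationary solutions $u_n$ of zero mean, all driven by that one force, such that
$$
\lim_{n\to\infty}\nu_n\|\nabla u_n\|_{L^2}^2=\varepsilon,\qquad
\|u_n\|_{L^\infty}\le\left(\log\frac1{\nu_n}\right)^{23}.
$$
This falls short of the full prediction in three respects. We do not remove the logarithm (its exponent is not optimized). The result holds along a sequence of viscosities, for particular solutions whose stability is not addressed. Finally, the proof uses the fact that a generic force has infinitely many Fourier modes. We show that the energy enters at wave numbers below $\log(1/\nu_n)$, not that it enters at fixed ones.

The second section fixes notation and shows that a stationary solution, after an arbitrarily small change, survives perturbations of the force. This is a simple case of the genericity theory of Foias and Temam (\cite{ft}). It reduces our problem to approximating an arbitrary force in $C^\infty$ by forces that sustain dissipative solutions.

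In the third section we construct a stationary Euler flow of zero mean whose linearization approximately absorbs a given force. Sweeping by a fast uniform flow is an idea familiar from control theory (\cite{coron}) and from KAM constructions (\cite{bm}). The requirement of zero mean forces the flow to turn around, and this creates critical layers. We make them harmless by placing them where the flow is strongly centrifugally unstable. The equation that governs them is that of Howard and Gupta (\cite{hg}).

The fourth section provides the dissipation. We superpose, on a slightly deformed helical flow, stationary vortices whose wavelength is $\sqrt\nu$ up to logarithms. They are fed by the instability studied in (\cite{pedley}, \cite{ls}). The mean flow is kept marginally stable, as in the formal theory of short Taylor and G\"ortler vortices (\cite{hl}, \cite{deguchi}). An iteration that loses derivatives is stopped after finitely many steps, in the manner of (\cite{neishtadt}), and leaves an oscillating error smaller than any power of $\nu$. Leaving a flat remainder in a smooth force is also a feature of the forced blow up construction announced by OpenAI, for which see (\cite{lr}). We use no result from these works.

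The fifth section assembles the two flows, proves the main theorem by a category argument, and derives the constancy of the energy flux.

\section{The setup}

We use normalized Lebesgue measure on $\T^3={\mathbb R}^3/(2\pi{\mathbb Z})^3$. Let $\F$ be the Fr\'echet space of real, smooth, divergence-free vector fields of zero mean, and let $\PP$ be the Leray projector. The equations are
\be
\pa_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=f,\qquad\nabla\cdot u=0,
\la{ns}
\ee
with $f\in\F$. For divergence-free fields we write
$$
N_\nu(u)=\PP(u\cdot\nabla u)-\nu\Delta u,\qquad
{\mathcal L}_Uw=U\cdot\nabla w+w\cdot\nabla U.
$$
A stationary solution is a field $u\in\F$ with $N_\nu(u)=f$. It obeys the energy balance
\be
\nu\|\nabla u\|_{L^2}^2=\langle f,u\rangle .
\la{bal}
\ee
Throughout the paper $\ell=\log(1/\nu)$.

\begin{lemma}\la{robust}
Let $\nu>0$ and $u\in\F$. For all real $t$ outside a countable set the following holds. Every $f\in\F$ close enough in $L^2$ to $N_\nu(tu)$ equals $N_\nu(u_f)$ for some $u_f\in\F$, and $u_f\to tu$ in $H^2$ as $f\to N_\nu(tu)$ in $L^2$.
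\end{lemma}
\pf The map $N_\nu$ is smooth from the $H^2$ closure of $\F$ to its $L^2$ closure. Its derivative at $tu$ is $(I+tT)(-\nu\Delta)$, where $T=\PP{\mathcal L}_u(-\nu\Delta)^{-1}$ is compact. It is therefore invertible for all but countably many $t$. The inverse function theorem gives $u_f$, which is smooth by elliptic regularity. $\quad\Box$

\medskip
Let $q\in{\mathbb Z}^3$ be primitive and let $e=q/|q|$. Lines parallel to $e$ close up in $\T^3$, with length $2\pi|q|$. We fix two of them and a number $R>0$ so small that their closed neighborhoods ${\mathcal T}_1,{\mathcal T}_2$ of radius $6R$ are disjoint embedded tubes. In each tube we use cylindrical coordinates $(r,\vt,z)$, with $z$ defined modulo $2\pi|q|$ and $\pa_z=e$.

A {\em columnar flow} in a tube is a smooth vector field that equals $e$ outside the tube and equals
$$
U=\Omega(r)\pa_\vt+W(r)\pa_z
$$
inside. We require that $(\Omega,W)=(0,1)$ near $r=6R$, and that $\Omega=0$ and $W$ is constant near $r=0$. Then $U\cdot\nabla U=-r\Omega^2\nabla r$ is a gradient on $\T^3$, so $U$ is a stationary Euler flow. Its mean is a multiple of $e$.

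\section{Stationary inviscid solutions}

\begin{thm}\la{absorb}
Let $f\in\F$ be a trigonometric polynomial, and assume that $q\cdot n\ne0$ for every frequency $n$ of $f$. For every $j\in{\mathbb N}$ and $\eta>0$ there exist a columnar flow $U_1$ in ${\mathcal T}_1$ with zero mean and a trigonometric polynomial $\xi\in\F$ such that
$$
\|\PP{\mathcal L}_{U_1}(e\cdot\nabla\xi)-f\|_{H^j}\le\eta .
$$
\end{thm}
If a nonzero mean were allowed we could take $U_1=e$ and $\xi=(e\cdot\nabla)^{-2}f$.

We say that a field $F$ has axial frequency $k$ if $e\cdot\nabla F=ikF$. In the tube, a {\em mode} $(m,k)$ is a field whose cylindrical components are functions of $r$ times $e^{i(m\vt+kz)}$. We always have $k\neq0$. We set
$$
\sigma=m\Omega+kW,\qquad K^2=\frac{m^2}{r^2}+k^2 .
$$
For a mode, the equations ${\mathcal L}_Uw+\nabla p=f$, $\nabla\cdot w=0$ read
\be
\left\{
\begin{array}{l}
i\sigma w_r-2\Omega w_\vt+p'=f_r,\\
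i\sigma w_\vt+(2\Omega+r\Omega')w_r+\frac{im}{r}p=f_\vt,\\
i\sigma w_z+W'w_r+ikp=f_z,\\
\frac1r(rw_r)'+\frac{im}{r}w_\vt+ikw_z=0 .
\end{array}
\right.
\la{mode}
\ee
Where $\sigma\ne0$ we can eliminate $w_\vt,w_z$ and obtain a regular first order system for the pair $(p,w_r)$, which we call the Cauchy data. Where $\Omega=0$ and $W\ne0$, the substitution $w_r=ikWy$ turns this system into
\be
p'=f_r+k^2W^2y,\qquad
\frac1r(ry)'=\frac{1}{k^2W^2}\left(K^2p+\frac{im}{r}f_\vt+ikf_z\right).
\la{jet}
\ee
In the next two lemmas we are given finitely many modes, with right-hand sides that are analytic in $r\in(0,5R]$. The first lemma reverses the direction of the flow.

\begin{lemma}\la{turn}
There is a smooth profile $(\Omega,W)$, equal to $(0,-1)$ for $r\le2R$ and to $(0,1)$ for $r\ge3R$, with the following property. For all $r_-\in(0,2R)$ and $r_+\in(3R,5R)$ outside a countable set, each of the systems (\ref{mode}) has a $C^{j+2}$ solution on $(0,5R]$ with $w_r(r_-)=w_r(r_+)=0$.
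\end{lemma}
\pf Let $\Theta(r)$ be smooth, equal to $\pi$ for $r\le2R$ and to $0$ for $r\ge3R$, and analytic with $\Theta'<0$ in between. We take
$$
(\Omega,W)=S(r)(\sin\Theta,\cos\Theta),\qquad S>0 .
$$
For each mode, $\sigma=S(m\sin\Theta+k\cos\Theta)$ has exactly one zero $r_c$. This zero is simple, lies in $(2R,3R)$ and does not depend on $S$. We choose $S$ smooth, equal to $1$ outside $(2R,3R)$, and equal to $e^{-\Lambda(r-r_c)}$ near each of the finitely many points $r_c$. The number $\Lambda$ will be large.

Near $r_c$ we have $\Omega k\ne0$. We set
$$
Y=rw_r,\qquad c_1=\frac mrw_\vt+kw_z,\qquad c_2=kw_\vt-\frac mrw_z,
$$
and denote by $F_1,F_2,\dots$ analytic functions that are linear in $f$. The last equation in (\ref{mode}) gives $c_1=iY'/r$. The second and third are equivalent to
\be
iK^2p=\frac{\sigma Y'}{r}-\left(\sigma'+\frac{2m\Omega}{r}\right)\frac Yr+F_1,\qquad
i\sigma c_2+Q\frac Yr=F_2,
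\la{two}
\ee
where $Q=k(2\Omega+r\Omega')-mW'/r$. The first equation gives
$$
c_2=\frac{K^2}{2\Omega k}\left(\frac{i\sigma Y}{r}+p'-f_r\right)-\frac{m}{rk}c_1 .
$$
We substitute here the expressions for $p$ and $c_1$. The terms in $Y'$ that do not contain a factor $\sigma$ cancel, and we obtain
$$
c_2=-\frac{i\sigma Y''}{2\Omega kr}+\sigma a_1Y'+a_2Y+F_3
$$
with analytic $a_1,a_2$. Thus $p,c_1,c_2$ are expressed through $Y,Y',Y''$ without division by $\sigma$. What remains is the second equation in (\ref{two}), which becomes
\be
\sigma^2(Y''+a_3Y')+(2\Omega kQ+\sigma a_4)Y=F_4
\la{frob}
\ee
with analytic $a_3,a_4$. This equation has a regular singular point at $r_c$. At that point $kW=-m\Omega$, so the indicial equation is
$$
\sigma'(r_c)^2\mu(\mu-1)=-2\Omega kQ(r_c)=2\Lambda\,(r\Omega^2K^2)(r_c)+c .
$$
The numbers $\sigma'(r_c)\ne0$, $(r\Omega^2K^2)(r_c)>0$ and $c$ do not depend on $\Lambda$. We choose $\Lambda$ so that, for every mode, the larger root $\mu$ exceeds $j+4$ and is not an integer. The other root $1-\mu$ is negative.

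By the method of Frobenius, (\ref{frob}) has an analytic solution near $r_c$. On each side of $r_c$ it also has a homogeneous solution equal to $|r-r_c|^\mu$ times a nonvanishing analytic function. Extended by zero to the other side, such a solution is of class $C^{j+4}$. These three functions give $C^{j+2}$ solutions of (\ref{mode}) or of its homogeneous version. They continue to $(0,5R]$ because $\sigma$ has no other zero.

Consider the homogeneous solution supported in $r\geq r_c$. Its radial component is analytic for $r>3R$. It is not identically zero there, since otherwise (\ref{jet}) would give $p=0$ and the solution would be trivial. So it has only countably many zeros there. The same holds in $r<2R$ for the solution supported in $r\le r_c$. If $r_\pm$ avoid these zeros, we add multiples of the two homogeneous solutions to the particular one and obtain $w_r(r_\pm)=0$. $\quad\Box$

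\medskip
The second lemma says that a thin fast jet acts as a rigid wall.

\begin{lemma}\la{wall}
Let $r_*\in(0,5R)$ and $\Phi>0$, and let two numbers $p_-,p_+$ be given for each mode. For small $d>0$ there are smooth functions $W_d\ge1$, equal to $1$ outside $(r_*,r_*+d)$, with $\int(W_d-1)r\,dr=\Phi$ and with the following property. For the profile $(0,\pm W_d)$, each system (\ref{mode}) has a solution whose Cauchy data at $r_*$ and at $r_*+d$ converge, as $d\to0$, to $(p_-,0)$ and $(p_+,0)$.
\end{lemma}
\pf First let $W_d$ be constant on $(r_*,r_*+d)$, with the constant determined by $\Phi$. Then $T=dW_d^2\to\infty$. In the variables $t=(r-r_*)/d$ and $\hat y=k^2Ty$, the system (\ref{jet}) is an $O(d)$ perturbation of
$$
\pa_tp=\hat y,\qquad \pa_t\hat y=0,\qquad 0\le t\le1 .
$$
The solution that starts from $p=p_-$, $\hat y=p_+-p_-$ therefore ends with $p\to p_+$, and $y\to0$ uniformly. For fixed $d$, solutions of (\ref{jet}) depend continuously on $W^2$ and $W^{-2}$ in $L^1$. So we may replace the step by a nearby smooth function with the same value of $\Phi$. $\quad\Box$

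\medskip
\noindent{\bf Proof of Theorem \ref{absorb}.} The force is a finite sum of divergence-free fields with nonzero axial frequencies. It suffices to find $U_1$, and fields $w,p$ of class $C^{j+1}$ composed of the same axial frequencies, such that $\nabla\cdot w=0$ and ${\mathcal L}_{U_1}w+\nabla p-f$ is as small as we please in $C^j$. Indeed, we then take real parts and approximate $w$ in $C^{j+1}$ by a Fej\'er mean. That mean contains only frequencies $n$ with $e\cdot n\ne0$, so it has the form $e\cdot\nabla\xi$.

We work with each axial frequency $k$ separately, except that the profile is chosen for all of them at once. Whenever we cut off or interpolate, we do so with $p$ and the two components of $w$ orthogonal to $e$. We then recover $w_z$ from $\nabla\cdot w=0$, which is a local operation because $k\ne0$. This is done only on fixed intervals where $U_1=\pm e$. There, a change that is small in $C^{j+1}$ produces a small error in $C^j$, with constants that do not depend on the rest of the profile.

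{\em The exterior.} In $\T^3\setminus\{r<4R\}$ we solve $\Delta p=0$ with $\pa_rp=f_r$ on the boundary. The data have zero average, and the solution of zero mean has axial frequency $k$ by uniqueness. The field $w=(f-\nabla p)/(ik)$ is divergence-free, satisfies ${\mathcal L}_ew+\nabla p=f$, and has $w_r=0$ at $r=4R$.

Let $\chi(r)$ equal $1$ for $r\le5R$ and $0$ near $6R$. From $w$, $p$ and $f$ we subtract $\chi$ times the sum of their modes with $|m|>m_0$. These tails tend to zero in $C^\infty$, so for large $m_0$ the resulting errors are as small as we please. We fix $m_0$. In $r\le5R$ only finitely many modes remain, and the exterior solution solves (\ref{mode}) exactly on $[4R,5R]$. We continue it as a solution with $(\Omega,W)=(0,1)$ to smaller $r$.

{\em The annulus.} We apply Lemma \ref{turn} to the remaining modes, with $r_-\in(R/2,R)$ and with $r_+$ close to $4R$. The radial velocity of the exterior solution at $r_+$ is as small as we please, because it vanishes at $4R$.

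{\em The core.} For $r\le r_-$ the flow is $-e$. There $w=-f/(ik)$, $p=0$ is a smooth solution. A smooth homogeneous solution is $p=I_m(|k|r)e^{i(m\vt+kz)}$, $w=\nabla p/(ik)$, where $I_m$ is the modified Bessel function. Since $I_m'$ has no positive zero, a combination satisfies $w_r(r_-)=0$.

{\em The walls.} We now have three solutions whose radial velocities vanish, or nearly vanish, at $r_\pm$, and whose pressures jump there. Using Lemma \ref{wall}, with $p_\mp$ the pressures on the inner and outer sides, we insert a jet $-W_d$ at $r_-$ and a jet $+W_d$ at $r_+$. This defines $U_1$. The two jets contribute to the mean with opposite signs, so we can choose their parameters $\Phi$ to make the mean of $U_1$ zero.

We continue the solutions of Lemma \ref{wall} to both sides of the jets. For small $d$ their Cauchy data are as close as we please to those of the neighboring solutions. They are therefore close to these solutions in $C^{j+1}$ on the fixed intervals $[R/4,R/2]$, $[3R/2,2R]$, $[3R,7R/2]$ and $[9R/2,5R]$. Interpolating on these four intervals finishes the proof. $\quad\Box$

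\section{Stationary viscous vortices}

For a volume preserving diffeomorphism $h$ we write $h_*V=(Dh\,V)\circ h^{-1}$. This operation preserves the condition $\nabla\cdot V=0$. If $h-\mathrm{id}$ is periodic, it also preserves the mean of a divergence-free field.

\begin{thm}\la{vort}
Let $\xi\in\F$ be a trigonometric polynomial and let $\varepsilon>0$. Let $s=\sqrt2/(n_0|q|)$, where $n_0$ is a large integer. For every small $\nu$ there exist a number $M$ with $M/\ell^{22}\to1$, a columnar flow $U_2$ in ${\mathcal T}_2$ with mean $e$, and a field $v\in\F$ supported in ${\mathcal T}_2$, with the following properties. Let $h$ be the flow of $\xi$ at time $M^{-2}$. Then, for every $j$, as $\nu\to0$,
\begin{enumerate}
\item[(1)] $\limsup\|U_2-e\|_{C^j}\le C_js$, where $C_j$ does not depend on $s$;
\item[(2)] $\|N_\nu(Mh_*(U_2+v))-N_\nu(Mh_*U_2)\|_{H^j}\to0$;
\item[(3)] $\|v\|_{L^\infty}\to0$ and $\nu M^2\|\nabla h_*v\|_{L^2}^2\to\varepsilon$.
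\end{enumerate}
\end{thm}

The proof occupies this section. Constants may depend on $q,R,\xi,\varepsilon,s$, but not on $\nu$. We set
$$
m=\left\lfloor s\,\ell^{11}\nu^{-1/2}\right\rfloor,\qquad M=\frac{\nu m^2}{s^2},\qquad
\tau=M^{-3/2},\qquad L=\ell^{3/2}.
$$
We choose $s_\nu$ with $m|q|s_\nu\in{\mathbb Z}$ and $|s_\nu-s|\le1/m$. The phase
$$
\theta=m(\vt-s_\nu z)
$$
is then well defined modulo $2\pi$.

We pull the equation back by $h$. Let $g$ be the pull-back of the Euclidean metric; it has the Euclidean volume form. We use the commuting vector fields
$$
E_1=\pa_r,\qquad E_2=\pa_z+s_\nu\pa_\vt,\qquad E_3=\pa_\vt
$$
for $r$ in $I=[R,4R]$. If $u=Mh_*V$ with $V=V^iE_i$, then $u\cdot\nabla u-\nu\Delta u$ is $M^2$ times the push-forward of the field with covariant components
\be
{\mathcal R}_i(V)=g_{ij}\left(V^kE_kV^j+\Gamma^j_{kl}V^kV^l-\frac{s^2}{m^2}\left(g^{kl}E_kE_lV^j+\cdots\right)\right).
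\la{res}
\ee
Here $\Gamma^j_{kl}$ are the Christoffel symbols of $g$, and the dots stand for a linear operator of first order. Gradients have covariant components $E_ip$.

All coefficients in (\ref{res}) are periodic in $(\vt,z)$ and holomorphic in a fixed complex neighborhood of the region $r\in I$. In that neighborhood they are within $O(M^{-2})$ of their limits, which correspond to $h=\mathrm{id}$ and $s_\nu=s$. With $D=1+s^2r^2$, the limits satisfy
\be
\begin{array}{c}
g_{11}=1,\quad g_{12}=g_{13}=0,\quad g_{22}=D,\quad g_{23}=sr^2,\quad g^{33}=D/r^2,\\[4pt]
\nabla_{E_2}E_2=-s^2rE_1,\qquad\nabla_{E_1}E_2=\nabla_{E_2}E_1=(s/r)E_3 .
\end{array}
\la{geom}
\ee
We define functions $W>0$, $\lambda$ and $B$ on $I$ by
$$
(DW)^2=1-s^2\int_R^r\frac{(1+s^2t^2)^4}{t^5}\,dt,\qquad\lambda=\frac{s^2D}{r^2},\qquad B=\frac{2r^3W}{D}.
$$
For small $s$ they are analytic and positive, and $W-1=O(s^2)$ in every $C^j(I)$. They satisfy
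\be
2s^2rW=\lambda B,\qquad\frac{(DW)'}{D}=-\frac\lambda B .
\la{marg}
\ee
These identities say that on the helical flow $WE_2$ the centrifugal growth rate equals the viscous decay rate $\lambda$ at every radius.

From now on we treat $\theta$ as an independent periodic variable. On functions of $(r,\vt,z,\theta)$ the fields $E_1,E_2$ act as before, while $E_3$ acts as $m{\mathcal D}$, where
$$
{\mathcal D}=\pa_\theta+m^{-1}\pa_\vt .
$$
We expand such functions in Fourier series in $(\vt,z,\theta)$, with frequencies $k$ and coefficients $F_k(r)$. For $1\le\rho\le4$ we put
$$
\|F\|_\rho=\sum_k\sum_{l\ge0}e^{\rho|k|^{1/3}}\frac{\rho^l}{(l!)^3}\|\pa_r^lF_k\|_{L^\infty(I)} .
$$
By the Leibniz rule these are algebra norms. They control every $C^j$ norm. They are bounded on functions that are bounded and holomorphic in a fixed complex neighborhood, and integration in $r$ is bounded in them. The inequalities $|k|e^{-\sigma|k|^{1/3}}\le C\sigma^{-3}$ and $(l+1)^3e^{-\sigma l/4}\le C\sigma^{-3}$, for $0<\sigma\le3$, give
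\be
\|\pa F\|_{\rho-\sigma}\le C\sigma^{-3}\|F\|_\rho
\la{loss}
\ee
for any first derivative $\pa$.

The envelope of the vortices is
$$
A(r)=\exp\left(-\frac1{y(r)+1/L}\right),\qquad y(r)=(r-2R)^2(r-3R)^2 .
$$

\begin{lemma}\la{env}
We have $\|A\|_4+\|A'\|_4\le C$, and $\|A^{-1}\pa_r^iA\|_4\le m^{1/2}$ for $i\le3$ and small $\nu$. Where $Ly\le1$ we have $|\pa_r^lA|\le C_lL^le^{-L/6}$.
\end{lemma}
\pf Let $r\in I$ and $t=y(r)+1/L$. On a complex disk of radius $ct$ around $r$, the function $y+1/L$ stays within $t/4$ of $t$. Hence $|A|\le e^{-1/(3t)}$ on that disk, and
$$
|\pa_r^lA(r)|\le l!\,(ct)^{-l}e^{-1/(3t)}\le C^{l}(l!)^2 .
$$
This gives the first and the last assertion. On the same disk $|A^{-1}\pa_r^iA|\le CL^6$, and $t\ge1/L$. Therefore
$$
\|A^{-1}\pa_r^iA\|_4\le CL^6\sum_l\frac{(CL)^l}{(l!)^2}\le CL^6e^{C\sqrt L}.
$$
This is less than $m^{1/2}$ because $\sqrt L=\ell^{3/4}$ and $\log m\ge\ell/2$. $\quad\Box$

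\medskip
The amplitude of the vortices is $\delta=\tau\sqrt{\varepsilon/(c_*s^2)}$, where
$$
c_*=\frac12\int_{\{2R<r<3R\}}e^{-2/y}(B^2+D)\frac{D}{r^2}\,dx .
$$
The unknown is $X=(a,b,\pi,G,\beta)$. Here $a,b,\pi$ are real functions of $(r,\vt,z,\theta)$ with zero average in $\theta$, and $G,\beta$ are real functions of $r$. We set
\be
\begin{array}{l}
U=(W+G/D)E_2+m^{-1}\beta E_3,\\[4pt]
\alpha^1=\delta A\,(B\sin\theta+a),\qquad\alpha^2=\delta A\,(\sin\theta+b),\\[4pt]
v=({\mathcal D}\alpha^1)E_1+({\mathcal D}\alpha^2)E_2-m^{-1}\left(r^{-1}\pa_r(r\alpha^1)+E_2\alpha^2\right)E_3,\\[4pt]
p=m^{-1}\delta A\,(\pi_0+\pi).
\end{array}
\la{ans}
\ee
The function $\pi_0(r,\theta)$ will be specified in the next lemma. The divergence of $v$ is $r^{-1}\pa_r(rv^1)+E_2v^2+E_3v^3=0$. The functions $G$ and $\beta$ adjust the growth rate and the frequency of the vortices, and they keep $U$ columnar.

Let ${\mathcal E}(X)$ be the triple
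\be
\frac1{\delta A}\left({\mathcal R}_i(U+v)-{\mathcal R}_i(U)+E_ip\right),\qquad i=1,2,3,
\la{err}
\ee
with its average in $\theta$ removed.

\begin{lemma}\la{struct}
For a suitable analytic $\pi_0$ we have ${\mathcal E}(X)={\mathcal A}X+{\mathcal Q}(X)$, with the following properties. The linear operator ${\mathcal A}$ does not depend on $\nu$. It has a right inverse ${\mathcal K}$ on real triples with zero average in $\theta$, and
\be
\|{\mathcal K}F\|_{\rho-\sigma}\le C\sigma^{-12}\|F\|_\rho .
\la{inv}
\ee
Moreover $\|{\mathcal Q}(0)\|_4\le C\tau$, and
\be
\|{\mathcal Q}(X)-{\mathcal Q}(\tilde X)\|_{\rho-\sigma}\le C\sigma^{-9}\left(\tau+\|X\|_\rho+\|\tilde X\|_\rho\right)\|X-\tilde X\|_\rho .
\la{lip}
\ee
\end{lemma}
\pf By (\ref{res}) and (\ref{ans}), the expression (\ref{err}) is a finite sum of monomials of degree at most two in $X$ and its derivatives. Each monomial contains at most three derivatives of $X$ in total. We sort the terms into three classes.

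The first class consists of the terms that retain a factor $m^{-1}$ after $E_3$ is replaced by $m\pa_\theta+\pa_\vt$. It contains $E_1p$ and $E_2p$. It contains all viscous terms except those in which $\pa_\theta^2$ acts on $v^1$ or $v^2$. It also contains all terms with $v^3$ except $v^3E_3v^j$, $j=1,2$. The envelope enters each coefficient through one factor $A^{-1}\pa_r^iA$, $i\le3$, possibly multiplied by $A$ or $A'$. By Lemma \ref{env} these coefficients are $O(m^{-1/2})$ in $\|\cdot\|_4$.

The second class consists of the remaining terms that are quadratic in $v$. Each contains at most one radial derivative of $A$. After division by $\delta A$ their coefficients are $\delta A$ or $\delta A'$ times analytic functions, so they are $O(\tau)$.

The third class consists of the remaining terms, which are linear in $v$ and $p$. They contain no radial derivative of $v$ or $p$, so $\delta A$ cancels. We replace the coefficients of (\ref{res}) by their limits, and $E_2$ by $\pa_s=\pa_z+s\pa_\vt$. This changes the coefficients by $O(M^{-2})$. Let
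$$
\hat W=W+G/D,\qquad\hat v^1=B\cos\theta+\pa_\theta a,\qquad\hat v^2=\cos\theta+\pa_\theta b .
$$
By (\ref{geom}), the first two components of what is left are
\be
\begin{array}{l}
(\hat W\pa_s+\beta\pa_\theta-\lambda\pa_\theta^2)\hat v^1-2s^2r\hat W\hat v^2,\\[4pt]
D(\hat W\pa_s+\beta\pa_\theta-\lambda\pa_\theta^2)\hat v^2+(D\hat W)'\hat v^1 .
\end{array}
\la{lead}
\ee
The third component is $\pa_\theta(\pi_0+\pi)$ plus an expression of the same kind as (\ref{lead}).

At $X=0$ both lines of (\ref{lead}) vanish by (\ref{marg}). The third component is then $\pa_\theta\pi_0+c(r)\cos\theta$ with $c$ analytic, and we take $\pi_0=-c(r)\sin\theta$. We let ${\mathcal A}X$ be the part of these three components that is linear in $X$, and we put everything else in ${\mathcal Q}$. The coefficients of ${\mathcal Q}$ are $O(\tau)$ in degrees zero and one, and $O(1)$ in degree two. The estimates for ${\mathcal Q}$ now follow from (\ref{loss}).

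To solve ${\mathcal A}X=F$ we set
$$
V_\pm=\tfrac12\left(\pa_\theta b\pm\pa_\theta a/B\right),\qquad F_\pm=\tfrac12\left(F_2/D\pm F_1/B\right).
$$
By (\ref{marg}), the first two equations become
\be
(W\pa_s-\lambda\pa_\theta^2-\lambda)V_++\left(\frac{BG'}{2D}-\frac{s^2rG}{BD}\right)\cos\theta-\beta\sin\theta=F_+,
\la{plus}
\ee
\be
(W\pa_s-\lambda\pa_\theta^2+\lambda)V_-+\left(\frac{BG'}{2D}+\frac{s^2rG}{BD}\right)\cos\theta=F_- .
\la{minus}
\ee
On $e^{i(k_1\vt+k_2z+n\theta)}$, $n\ne0$, the operators acting on $V_\pm$ are multiplication by
$$
W\left(i\omega+\frac\lambda W(n^2\mp1)\right),\qquad\omega=k_2+sk_1 .
$$
Suppose $n^2\mp1\ne0$. The real part of $\lambda/W$ is bounded below in a complex neighborhood of $I$. So the reciprocal of the multiplier is holomorphic and bounded there, uniformly in $(k_1,k_2,n)$.

The only other case is $n=\pm1$ in (\ref{plus}), where the multiplier is $iW\omega$. Since $k_2\in|q|^{-1}{\mathbb Z}$ and $|q|s=\sqrt2/n_0$, we have $|\omega|\ge c/(1+|k_1|)$ unless $k_1=k_2=0$. Division by $\omega$ thus costs one derivative.

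The part of $F_+$ with $k_1=k_2=0$, $n=\pm1$ has the form $c_1(r)\cos\theta+c_2(r)\sin\theta$. We set this part of $V_+$ equal to zero, take $\beta=-c_2$, and solve
$$
\frac{BG'}{2D}-\frac{s^2rG}{BD}=c_1,\qquad G(R)=0,
$$
with an analytic integrating factor. Both $G$ and $G'$ are bounded in terms of $\|c_1\|_\rho$. Equation (\ref{minus}) then gives $V_-$, and integration in $\theta$ gives $a$ and $b$.

Finally, the third equation expresses $\pa_\theta\pi$ through $F_3$ and at most three derivatives of $a,b,G,\beta$. All its terms have zero average in $\theta$, so it determines $\pi$. At most four derivatives have been lost in all, and (\ref{loss}) gives (\ref{inv}). $\quad\Box$

\begin{lemma}\la{iter}
For small $\nu$ there exists $X$ with $\|X\|_2\le C\tau$ and $\|{\mathcal E}(X)\|_1\le C2^{-L}$.
\end{lemma}
\pf Let $J=\lfloor L\rfloor$ and $\rho_n=3-n/J$. We define
$$
X_0=0,\qquad X_{n+1}=-{\mathcal K}{\mathcal Q}(X_n).
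$$
Then $\|X_1\|_3\le C_1\tau$. We claim that
\be
\|X_{n+1}-X_n\|_{\rho_n}\le2^{-n}C_1\tau,\qquad0\le n\le J .
\la{halve}
\ee
If this holds for all indices below $n$, then $X_n$ and $X_{n-1}$ have norm at most $2C_1\tau$ in $\|\cdot\|_{\rho_{n-1}}$. Using (\ref{lip}) and (\ref{inv}) with $\sigma=1/(2J)$ we get
$$
\|X_{n+1}-X_n\|_{\rho_n}\le CJ^{21}\tau\,\|X_n-X_{n-1}\|_{\rho_{n-1}} .
$$
Since $J^{21}\tau=O(\ell^{63/2-33})\to0$, the factor is less than $1/2$, and (\ref{halve}) follows. We take $X=X_{J+1}$. Then ${\mathcal E}(X)={\mathcal Q}(X_{J+1})-{\mathcal Q}(X_J)$, and (\ref{lip}) gives the bound. $\quad\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{vort}.} We take $X$ from Lemma \ref{iter}. Let $\chi$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. In (\ref{ans}) we replace $A$ by
$$
\tilde A=A\,\chi(Ly)\,{\bf 1}_{[2R,3R]}
$$
and substitute $\theta=m(\vt-s_\nu z)$. Then $v$ and $p$ are smooth and supported in $2R\le r\le3R$. We have $rv^i=E_j\Psi^{ij}$, where $\Psi$ is antisymmetric with $\Psi^{12}=0$, $\Psi^{13}=r\alpha^1/m$ and $\Psi^{23}=r\alpha^2/m$. So $v$ is the curl of a field supported in the tube, and $v\in\F$.

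Let $\chi_1(r)$ be supported in $(R,4R)$ and equal to $1$ near $[2R,3R]$. Let $\chi_2(r)\geq0$ be a bump function supported in $(4R,5R)$. We set
$$
U_2=e+\chi_1(U-e)+c\chi_2e,
$$
with $c$ chosen so that the mean is $e$. This is a columnar flow. Property (1) holds because $W-1=O(s^2)$, $s_\nu\to s$, and $G,\beta\to0$ in every $C^j$.

To prove (2) it is enough to show that
\be
M^2\|{\mathcal R}_i(U_2+v)-{\mathcal R}_i(U_2)+E_ip\|_{C^j}\to0,\qquad i=1,2,3 .
\la{goal}
\ee
The expression inside the norm vanishes outside $2R\le r\le3R$. Where $Ly\le1$, each of its terms contains $\tilde A$ or a derivative of $\tilde A$. By Lemma \ref{env} its $C^j$ norm there is at most $(mL)^{C_j}e^{-L/6}$.

Where $Ly>1$ we have $\tilde A=A$, and the expression equals $\delta A\,{\mathcal E}(X)$ plus its own average in $\theta$. The first part is $O(m^j2^{-L})$ in $C^j$. The terms linear in $v$ or $p$ have zero average in $\theta$. So the second part is the average of $g_{ij}(v^kE_kv^j+\Gamma^j_{kl}v^kv^l)$. It does not depend on $\theta$, and it is $O(\delta^2)$ in $C^j$, because in this expression $m$ appears only through $m^{-1}$ and all derivatives of $A$ and $X$ are bounded. Now $M^2\delta^2=O(1/M)$, and $e^{-L/6}$ is smaller than every power of $\nu$. This proves (\ref{goal}).

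Finally, $v=O(\delta)$, and the leading part of $v$ is $\delta\tilde A(BE_1+E_2)\cos\theta$. Its gradient is dominated by the derivative of the phase. By (\ref{geom}),
$$
|\nabla^gv|_g^2=\delta^2m^2\left(\tilde A^2(B^2+D)\frac{D}{r^2}\sin^2\theta+o(1)\right)
$$
uniformly. The function $\tilde A$ converges boundedly to $e^{-1/y}$ on $(2R,3R)$, and $\sin^2\theta$ has average $1/2$ in $\vt$. Therefore
$$
\nu M^2\|\nabla h_*v\|_{L^2}^2=\nu m^2M^2\delta^2(c_*+o(1))=s^2M^3\delta^2(c_*+o(1))\to\varepsilon .
$$
This proves (3). $\quad\Box$

\section{Long time averages and the inviscid limit}

We first combine the two constructions. The next theorem holds for every force and every small viscosity, at the price of a small error.

\begin{thm}\la{dense}
Let $f\in\F$, $\varepsilon>0$, $j\in{\mathbb N}$ and $\eta>0$. For every sufficiently small $\nu$ there exists $u\in\F$ such that
$$
\|N_\nu(u)-f\|_{H^j}<\eta,\qquad
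\left|\nu\|\nabla u\|_{L^2}^2-\varepsilon\right|<\eta,\qquad
\|u\|_{L^\infty}<\ell^{23}.
$$
\end{thm}
\pf We may assume that $f$ is a trigonometric polynomial. If $n_1$ is a large integer, then $q=(1,n_1,n_1^2)$ is orthogonal to none of its frequencies. Theorem \ref{absorb} gives $U_1$ and $\xi$ such that $w=e\cdot\nabla\xi$ satisfies
\be
\|\PP{\mathcal L}_{U_1}w-f\|_{H^j}\le\eta/2 .
\la{half}
\ee
With this $\xi$, and with $s$ to be chosen, Theorem \ref{vort} gives $M,h,U_2,v$. We define
$$
\bar u=M\left(U_1-e+h_*U_2\right),\qquad u=\bar u+Mh_*v .
$$
These fields are divergence-free. They have zero mean because $U_1$ and $v$ have zero mean and $U_2$ has mean $e$. We have $\|u\|_{L^\infty}=O(M)$, which is less than $\ell^{23}$ for small $\nu$. Also $\nu\|\nabla\bar u\|_{L^2}^2=O(\nu M^2)\to0$, so $\nu\|\nabla u\|_{L^2}^2\to\varepsilon$ by property (3).

For small $\nu$ the field $U_1-e$ vanishes near the support of $h_*v$. Thus $N_\nu(u)-N_\nu(\bar u)$ is exactly the difference in property (2), and it tends to zero in $H^j$.

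It remains to compute $N_\nu(\bar u)$. The tubes are disjoint, so $U_0=U_1+U_2-e$ is a stationary Euler flow. Expanding the flow of $\xi$ we obtain, in every $C^l$ norm,
$$
\bar u=MU_0+M^{-1}\tilde w+O(M^{-3}),\qquad
\tilde w=w+(U_2-e)\cdot\nabla\xi-\xi\cdot\nabla(U_2-e).
$$
Consequently
$$
N_\nu(\bar u)=\PP{\mathcal L}_{U_0}\tilde w+O(M^{-2}+\nu M)
$$
in $H^j$. By property (1),
$$
\limsup_{\nu\to0}\|{\mathcal L}_{U_0}\tilde w-{\mathcal L}_{U_1}w\|_{H^j}\le Cs,
$$
where $C$ does not depend on $s$. We choose $s$ so that $Cs<\eta/2$, and (\ref{half}) concludes the proof. $\quad\Box$

\medskip
We can now remove the error and hold the force fixed.

\begin{thm}\la{main}
Let ${\mathcal N}\subset(0,1)$ be any set of viscosities that accumulates at $0$. There exists a dense $G_\delta$ set ${\mathcal G}\subset\F$ with the following property. For every $f\in{\mathcal G}$ and every $\varepsilon>0$ there are $\nu_n\in{\mathcal N}$, $\nu_n\to0$, and $u_n\in\F$, $p_n\in C^\infty(\T^3)$ such that
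$$
u_n\cdot\nabla u_n-\nu_n\Delta u_n+\nabla p_n=f,
$$
\be
\lim_{n\to\infty}\nu_n\|\nabla u_n\|_{L^2}^2=\varepsilon,\qquad
\|u_n\|_{L^\infty}\le\left(\log\frac1{\nu_n}\right)^{23}.
\la{pay}
\ee
\end{thm}
\pf Let $\varepsilon'>0$ be rational and let $n\geq1$. Consider the set of $f\in\F$ for which there exist $\nu\in{\mathcal N}\cap(0,1/n)$ and $u\in\F$ with $N_\nu(u)=f$ and
\be
\left|\nu\|\nabla u\|_{L^2}^2-\varepsilon'\right|<\frac1n,\qquad\|u\|_{L^\infty}<\ell^{23}.
\la{open}
\ee
Let ${\mathcal G}(\varepsilon',n)$ be the interior of this set. We claim that it is dense.

Let ${\mathcal O}\subset\F$ be open and nonempty. By Theorem \ref{dense} there are $\nu\in{\mathcal N}\cap(0,1/n)$ and $u\in\F$ that satisfy (\ref{open}) and $N_\nu(u)\in{\mathcal O}$. The same is true of $tu$ for $t$ near $1$. We choose such a $t$ outside the exceptional set of Lemma \ref{robust}. For fixed $\nu$ the conditions (\ref{open}) are open in $H^2$. Hence $N_\nu(tu)$ belongs to ${\mathcal G}(\varepsilon',n)\cap{\mathcal O}$, which proves the claim.

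By Baire's theorem, the intersection ${\mathcal G}$ of the countably many sets ${\mathcal G}(\varepsilon',n)$ is a dense $G_\delta$. Given $f\in{\mathcal G}$ and $\varepsilon>0$, we take positive rationals $\varepsilon_n\to\varepsilon$ and use $f\in{\mathcal G}(\varepsilon_n,n)$. $\quad\Box$

\medskip
The solution of (\ref{ns}) with viscosity $\nu_n$ and initial datum $u_n$ is $u_n$ itself. Its long time averages are given by the Dirac measure at $u_n$, which is a stationary statistical solution. So (\ref{pay}) says that $\varepsilon^{\nu_n}\to\varepsilon$, in the order of limits used in (\cite{cr}).

Let $P_\kappa$ be the projection on wave numbers of modulus at most $\kappa$. The flux of energy through $\kappa$ is
$$
\Pi_n(\kappa)=\langle u_n\cdot\nabla u_n,P_\kappa u_n\rangle .
$$

\begin{thm}\la{flux}
Let $f,\varepsilon,\nu_n,u_n$ be as in Theorem \ref{main}. Let $\ell_n=\log(1/\nu_n)$ and $Re_n=\|u_n\|_{L^2}/\nu_n$. Then $Re_n\to\infty$, and there is $c>0$ such that, for large $n$,
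\be
\nu_n\|\nabla u_n\|_{L^2}^2\ge\frac{c\,\|u_n\|_{L^2}^3}{(\log Re_n)^{69}} .
\la{sharp}
\ee
Moreover,
\be
\lim_{n\to\infty}\ \sup_{\ell_n\le\kappa\le\nu_n^{-1/2}\ell_n^{-24}}|\Pi_n(\kappa)-\varepsilon|=0 .
\la{const}
\ee
\end{thm}
\pf By (\ref{bal}) and (\ref{pay}), $\|u_n\|_{L^2}$ is bounded below. Hence $\log Re_n\ge\ell_n/2$ for large $n$, and (\ref{sharp}) follows from (\ref{pay}). We multiply the equation by $P_\kappa u_n$ and subtract (\ref{bal}):
$$
\Pi_n(\kappa)-\nu_n\|\nabla u_n\|_{L^2}^2=-\langle(I-P_\kappa)f,u_n\rangle-\nu_n\|\nabla P_\kappa u_n\|_{L^2}^2 .
$$
Because $f$ is smooth, the right-hand side is at most
$$
C\kappa^{-24}\ell_n^{23}+\nu_n\kappa^2\ell_n^{46}
$$
in absolute value. This is $O(1/\ell_n)$ in the stated range, which proves (\ref{const}). $\quad\Box$

\medskip
\noindent{\bf Remark.} By (\ref{sharp}), there is no open set of smooth forces on which the term $(U^\nu)^3$ in (\ref{dfb}) can be improved by a negative power of the Reynolds number. This is in contrast with two dimensions (\cite{ad}). There the enstrophy balance $\nu\|\Delta u\|_{L^2}^2=-\langle\Delta f,u\rangle$ gives, for every stationary solution,
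$$
\nu\|\nabla u\|_{L^2}^2\le\nu^{1/2}\|\Delta f\|_{L^2}^{1/2}\|u\|_{L^2}^{3/2},
$$
so (\ref{pay}) fails for every smooth force.

\begin{thebibliography}{99}
\bibitem{ad} A. Alexakis, C. R. Doering, Energy and enstrophy dissipation in steady state 2d turbulence, Phys. Lett. A {\bf 359} (2006), 652--657.
\bibitem{bm} P. Baldi, R. Montalto, Quasi-periodic incompressible Euler flows in 3D, Adv. Math. {\bf 384} (2021), 107730.
\bibitem{bcpw} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith, F. Weber, A sufficient condition for the Kolmogorov 4/5 law for stationary martingale solutions to the 3D Navier-Stokes equations, Commun. Math. Phys. {\bf 367} (2019), 1045--1075.
\bibitem{bccds} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis, M. Sorella, Onsager critical solutions of the forced Navier-Stokes equations, arXiv:2212.08413.
\bibitem{bdl} E. Bru\`e, C. De Lellis, Anomalous dissipation for the forced 3D Navier-Stokes equations, Commun. Math. Phys. {\bf 400} (2023), 1507--1533.
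\bibitem{ch} A. Cheskidov, Dissipation anomaly and anomalous dissipation in incompressible fluid flows, arXiv:2311.04182.
\bibitem{cp} A. Cheskidov, Q. Peng, Anomalous dissipation at Onsager-critical regularity, arXiv:2512.24568.
\bibitem{cr} P. Constantin, F. Ramos, Inviscid limit for damped and driven incompressible Navier-Stokes equations in ${\mathbb R}^2$, Commun. Math. Phys. {\bf 275} (2007), 529--551.
\bibitem{ctv} P. Constantin, A. Tarfulea, V. Vicol, Absence of anomalous dissipation of energy in forced two dimensional fluid equations, Arch. Ration. Mech. Anal. {\bf 212} (2014), 875--903.
\bibitem{coron} J.-M. Coron, On the controllability of 2-D incompressible perfect fluids, J. Math. Pures Appl. {\bf 75} (1996), 155--188.
\bibitem{deguchi} K. Deguchi, On high-Taylor-number Taylor vortices, J. Fluid Mech. {\bf 967} (2023), A11.
\bibitem{df} C. R. Doering, C. Foias, Energy dissipation in body-forced turbulence, J. Fluid Mech. {\bf 467} (2002), 289--306.
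\bibitem{ft} C. Foias, R. Temam, Structure of the set of stationary solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. {\bf 30} (1977), 149--164.
\bibitem{hl} P. Hall, W. D. Lakin, The fully nonlinear development of G\"ortler vortices in growing boundary layers, Proc. Roy. Soc. London A {\bf 415} (1988), 421--444.
\bibitem{hg} L. N. Howard, A. S. Gupta, On the hydrodynamic and hydromagnetic stability of swirling flows, J. Fluid Mech. {\bf 14} (1962), 463--476.
\bibitem{js} C. J. P. Johansson, M. Sorella, Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field, arXiv:2409.03599.
\bibitem{lr} Z. Lei, X. Ren, Finite-time blowup for Navier-Stokes with smooth forcing, Part II: Residual correction via oscillatory pulses, arXiv:2611.06869.
\bibitem{ls} S. Leibovich, K. Stewartson, A sufficient condition for the instability of columnar vortices, J. Fluid Mech. {\bf 126} (1983), 335--356.
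\bibitem{li} C. Li, An annular spiral construction for anomalous dissipation in the forced Navier-Stokes equations, arXiv:2611.29458.
\bibitem{neishtadt} A. I. Neishtadt, The separation of motions in systems with rapidly rotating phase, J. Appl. Math. Mech. {\bf 48} (1984), 133--139.
\bibitem{pedley} T. J. Pedley, On the instability of viscous flow in a rapidly rotating pipe, J. Fluid Mech. {\bf 35} (1969), 97--115.
\end{thebibliography}

\end{document}
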